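\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cj}[2]{{}^{#1}#2}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title[Commensurated subgroups of lattices]{The commensurated subgroups of a lattice in a higher rank Lie group}
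\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that for a cocycle with values in a totally disconnected locally compact group, the growth of indices of compact open subgroups is recorded by a canonical field of closed subgroups. Via this field, we prove the Margulis--Zimmer conjecture for all lattices, uniform or not, in simple Lie groups of real rank at least two: every commensurated subgroup is finite or has finite index. The conjecture additionally holds for irreducible lattices in higher rank semisimple Lie groups with at least one Kazhdan factor, and for the $S$-arithmetic groups lying above such lattices.
\end{abstract}
\maketitle
\tableofcontents

\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}
\section{Introduction}

Among the weakenings of normality, commensuration is the one that arises in arithmetic. A subgroup $\Lambda$ of $\Gamma$ is commensurated if it meets each of its conjugates in a subgroup of finite index, and the standard example is $\SL_n(\Zb)$ in $\SL_n(\Zb[1/p])$. Commensurated subgroups are also the link between discrete groups and totally disconnected locally compact (\tdlc) groups, since they are exactly the preimages of compact open subgroups under homomorphisms to such groups.

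By Margulis' normal subgroup theorem, a normal subgroup of an irreducible lattice of higher rank is finite or has finite index. In the late 1970s, Margulis and Zimmer conjectured that the commensurated subgroups are equally restricted: in an $S$-arithmetic group of higher rank, each should be finite or $S'$-arithmetic for some $S'\subseteq S$. See \cite{SW13} for the history. For a lattice in a real Lie group, the prediction is that a commensurated subgroup is finite or has finite index. Venkataramana \cite{V87} obtained the first cases. Shalom and Willis \cite{SW13} proved the conjecture for Chevalley groups such as $\SL_n(\Zb)$, $n\geq 3$, by combining the theory of \tdlc groups with bounded generation. Both works rest on unipotent elements. A uniform lattice has none, and it is not boundedly generated \cite{CRRZ22}. To our knowledge, the conjecture was not known for any uniform lattice in a real Lie group; see \cite{BFMvL} for a recent discussion.

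Our starting point is an idea of Reid and Wesolek \cite{RW18}, which has its origin in work of Caprace and Monod \cite{CM11}. A closed subgroup of a \tdlc group is observed through its action on the finitely many neighbors of a vertex in a coset graph. The observation is an integer which depends monotonically on the subgroup, and by compactness, its value on the intersection of a filtering family is already attained on a member of the family \cite[Lemma 3.1]{RW18}. Reid and Wesolek apply this to normal subgroups and obtain their essentially chief series.

The present article applies the same principle to the subgroups that fix longer and longer pieces of an orbit of a flow. We find that the exponential growth rate of commensuration indices along the flow is the mean of the logarithm of a cocycle with \emph{rational} values. In higher rank, such a cocycle over a real flow must have mean zero. Property (T) then turns subexponential growth into boundedness.

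\subsection{Statement of results}
Two subgroups of a group are \defbold{commensurate} if their intersection has finite index in both. A group $\Gamma$ \defbold{commensurates} $\Lambda$ if $\gamma\Lambda\gamma\inv$ is commensurate with $\Lambda$ for all $\gamma\in\Gamma$.

\begin{defn}
Let $H$ be a connected semisimple Lie group with finite center, no compact factors, and real rank at least two. An irreducible lattice $\Gamma\leq H$ is called a \defbold{higher rank lattice}. We say that $\Gamma$ \defbold{has a Kazhdan factor} if at least one simple factor of $H$ has property (T).
\end{defn}
\noindent The last condition says that some simple factor is not locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. It always holds when $H$ is simple.

\begin{thm}[See Corollary~\ref{cor:inner}]\label{thmintro:inner}
Let $\Gamma$ be a higher rank lattice with a Kazhdan factor. Then every commensurated subgroup of $\Gamma$ is finite or has finite index.
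\end{thm}

This follows from a fixed point theorem, which makes no assumption on the image of $\Gamma$.

\begin{thm}[See Theorem~\ref{thm:fixed}]\label{thmintro:fixed}
Let $\Gamma$ be a higher rank lattice with a Kazhdan factor and let $\varphi:\Gamma\rightarrow G$ be a homomorphism to a \tdlc group. Then $\varphi(\Gamma)$ normalizes a compact open subgroup of $G$.
\end{thm}

In the language of \cite{SW13}, $\Gamma$ has the outer commensurator-normalizer property. The conjecture for $S$-arithmetic groups is a consequence.

\begin{thm}[See Theorem~\ref{thm:S-arithmetic}]
Let $\Gb$ be a simply connected, absolutely almost simple group over a number field $k$, and suppose that $\Gb$ has rank at least two at some archimedean place. Let $S$ be a finite set of places containing the archimedean ones. Then every commensurated subgroup of an $S$-arithmetic subgroup of $\Gb(k)$ is finite or $S'$-arithmetic for some $S'\subseteq S$.
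\end{thm}

The main tool is a substitute for the multiplicative ergodic theorem, valid for cocycles into an arbitrary unimodular second countable \tdlc group. The terms below are defined in Section~\ref{sec:stable}.

\begin{thm}[See Theorem~\ref{thm:stable}]
The growth rate of an integrable cocycle equals the drift of each of its stable fields.
\end{thm}

\begin{rmk}
For a constant cocycle, this is close to the theorem of Baumgartner and Willis \cite{BW04} that the scale of an automorphism can be read off from the closure of its contraction group, and our stable fields are modeled on the groups $U_{++}$ of Willis \cite{W94}. The plan of proving that exponents vanish and then appealing to property (T) is familiar from the Zimmer program; compare \cite{BFH22}. Bounding a cocycle by means of a commuting group with spectral gap is also a known device; compare \cite{P08}.
\end{rmk}

\begin{rmk}
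We do not prove every case of the conjecture. If all simple factors of $H$ are locally isomorphic to groups $\SO(n,1)$ or $\SU(n,1)$, we obtain only the subexponential growth in Theorem~\ref{thm:sublinear}. We do not treat positive characteristic, nor $S$-arithmetic groups whose total rank at the archimedean places is at most one.
\end{rmk}

\section{Preliminaries}
\subsection{Notation and conventions}

We write $\cj{g}{A}:=gAg\inv$. The index of $B$ in $A$ is $|A:B|$. For commensurate subgroups $A$ and $B$, the \defbold{relative index} is
\[
[A:B]:=\frac{|A:A\cap B|}{|B:A\cap B|}\in\Qb_{>0}.
\]
It satisfies $[A:B][B:C]=[A:C]$. A non-empty family of subgroups is \defbold{filtering} if the intersection of any two members contains a member.

Suppose that a group $\Delta$ commensurates its subgroup $\Lambda$. The orbits of $\Lambda$ on $\Delta/\Lambda$ are then finite, so the closure of the image of $\Delta$ in $\Sym(\Delta/\Lambda)$ is a \tdlc group, called the \defbold{Schlichting completion}. The stabilizer of the coset $\Lambda$ is a compact open subgroup with preimage $\Lambda$. Any two compact open subgroups are commensurate, so the preimage of every compact open subgroup is commensurate with $\Lambda$.

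\subsection{Background on lattices}\label{sec:lattices}
Let $\Gamma\leq H$ be a higher rank lattice. Put $\Omega:=\Gamma\backslash H$, and let $m$ be the probability measure on $\Omega$ invariant under the right action of $H$. The space of $L^2$ functions of mean zero is $L^2_0(\Omega)$. We fix a point $o$ of the symmetric space of $H$ and set $|h|:=d(o,ho)$.

\begin{thm}[Margulis, \cite{M91}]\label{thm:NST}
The group $\Gamma$ is finitely generated, and each of its normal subgroups is finite or has finite index. In particular, every homomorphism $\Gamma\rightarrow\Rb$ is trivial.
\end{thm}

\begin{thm}[Howe--Moore, \cite{HM79}]\label{thm:mixing}
The matrix coefficients of $H$ on $L^2_0(\Omega)$ vanish at infinity. In particular, every non-compact closed subgroup of $H$ acts ergodically on $\Omega$.
\end{thm}

The next result is the strong spectral gap property. When $H$ has property (T), it follows from work of Cowling \cite{C79}. For the general case, see the introduction of \cite{KS09}.

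\begin{thm}\label{thm:gap}
Some tensor power of $L^2_0(\Omega)$ is weakly contained in the regular representation of $H$. Consequently, for every non-amenable closed subgroup $L\leq H$, there are a compact set $Q\subseteq L$ and $\kappa>0$ such that
\[
\|u\|_2\leq\kappa\sup_{l\in Q}\|u(\,\cdot\, l)-u\|_2\quad\text{for all }u\in L^2_0(\Omega).
\]
\end{thm}

Choose a Borel section $s:\Omega\rightarrow H$ such that $s(\omega)$ minimizes $|\cdot|$ on the coset $\omega$. The \defbold{return cocycle} is
\[
\sigma(\omega,h):=s(\omega)\,h\,s(\omega h)\inv\in\Gamma.
\]
It satisfies $\sigma(\omega,hh')=\sigma(\omega,h)\sigma(\omega h,h')$. The section sends compact sets to relatively compact sets, so $\sigma$ takes finitely many values on each compact subset of $\Omega\times H$. The following is thus obvious for uniform lattices. For non-uniform lattices, it rests on the theorem of Lubotzky--Mozes--Raghunathan \cite{LMR00}.

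\begin{thm}[Shalom, {\cite[\S 2]{S00}}]\label{thm:integrable}
The word length of $\sigma(\,\cdot\,,h)$ lies in $L^2(\Omega)$, and its norm is bounded as $h$ ranges over a compact set.
\end{thm}

\subsection{Degrees of closed subgroups}\label{sec:degree}
In this subsection and in Section~\ref{sec:stable}, $G$ is a unimodular second countable \tdlc group with Haar measure $\vol$. The set $\mc{U}$ of compact open subgroups of $G$ is countable. For $V\in\mc{U}$ and $g\in G$, put
\[
\ell_V(g):=\log|V:V\cap\cj{g}{V}|.
\]
The formula $\log(|A:A\cap B|\,|B:A\cap B|)$ defines a conjugation invariant metric on $\mc{U}$. By unimodularity, $\ell_V(g)$ is half the distance from $V$ to $\cj{g}{V}$. Hence $\ell_V(g\inv)=\ell_V(g)$ and $\ell_V(gg')\leq\ell_V(g)+\ell_V(g')$, and $\ell_V-\ell_W$ is bounded for all $V,W\in\mc{U}$. We fix $U\in\mc{U}$, normalize $\vol(U)=1$, and write $\ell:=\ell_U$.

\begin{defn}
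For $F$ a closed subgroup of $G$ and $A,B\in\mc{U}$, the \defbold{degree} of $F$ from $A$ to $B$ is
\[
\deg(F;A,B):=|F\cap A:F\cap A\cap B|.
\]
\end{defn}

If $A$ and $B$ are the stabilizers of two vertices of a graph, the degree is the size of the orbit of the second vertex under the stabilizer in $F$ of the first. We note that
\begin{equation}\label{eq:ratio}
[F\cap B:F\cap A]=\frac{\deg(F;B,A)}{\deg(F;A,B)}.
\end{equation}
The next lemma is the argument of \cite[Lemma 3.1]{RW18}, stated for subgroups that need not be normal.

\begin{lem}\label{lem:degree}
Let $A,B\in\mc{U}$.
\begin{enumerate}[(1)]
\item The integer $\deg(F;A,B)$ is the number of left cosets of $A\cap B$ in $A$ that meet $F$. It is thus non-decreasing in $F$ and at most $|A:A\cap B|$.
\item If $\mc{F}$ is a filtering family of closed subgroups of $G$, then there is $F\in\mc{F}$ such that $\deg(F;A,B)=\deg(\bigcap\mc{F};A,B)$.
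\end{enumerate}
\end{lem}
\begin{proof}
Claim $(1)$ is the orbit-stabilizer theorem. For $(2)$, each coset of $A\cap B$ is compact, so a coset that misses $\bigcap\mc{F}$ misses some member of $\mc{F}$. There are finitely many cosets in $A$, hence a single member of $\mc{F}$ misses all those that miss $\bigcap \mc{F}$.
\end{proof}

We shall also need the theorem of Schlichting \cite{Sch80} and Bergman--Lenstra \cite{BL89} in a canonical form. The proof follows Wagner \cite{Wa98}; we include it to make the measurability visible. A non-empty family $\mc{V}\subseteq\mc{U}$ is \defbold{bounded} if the indices $|V:V\cap V'|$ for $V,V'\in\mc{V}$ have a common bound.

\begin{lem}\label{lem:center}
There is a Borel map $\mc{V}\mapsto N(\mc{V})$ from the set of bounded families, viewed as a subset of $\{0,1\}^{\mc{U}}$, to $\mc{U}$ which is equivariant under conjugation.
\end{lem}
\begin{proof}
For $F$ a finite intersection of members of $\mc{V}$, set $d(F):=\max_{V\in\mc{V}}|F:F\cap V|$. This integer does not increase when $F$ shrinks. Let $d$ be its least value and let $\mc{F}$ be the set of $F$ attaining it. The family $\mc{F}$ is closed under finite intersections. For $F\in\mc{F}$, define
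\[
X(F):=\bigcap\{FV\mid V\in\mc{V}\text{ and }|F:F\cap V|=d\}.
\]
This is a non-empty compact union of right cosets of $F$. Its volume is at most $d\sup_{V\in\mc{V}}\vol(V)$, which is finite.

Suppose that $F'\leq F$ lie in $\mc{F}$. If $|F':F'\cap V|=d$, then $|F:F\cap V|=d$ and $F'V=FV$. Hence $X(F')$ contains $X(F)$ and is again a union of right cosets of $F$. Fixing $F$, we may therefore choose $F_1\leq F$ in $\mc{F}$ for which $X(F_1)$ has the largest volume. For any $F_2\in\mc{F}$, we then have $X(F_2)\subseteq X(F_1\cap F_2)=X(F_1)$.

The sets $X(F)$ thus have a largest member $X$, which is compact and open. Put $N(\mc{V}):=\{g\in G\mid gX=X\}\in\mc{U}$. The construction commutes with conjugation. It is Borel, because it only quantifies over the countably many compact open subsets of $G$.
\end{proof}

\section{Finiteness properties along the orbits of a cocycle}\label{sec:stable}
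We here show that the growth of $\ell$ along a cocycle, which is only subadditive, is computed by an additive quantity attached to closed subgroups.

\subsection{Invariant fields and their drift}
Let $T$ be an invertible ergodic measure preserving transformation of a standard probability space $(\Omega,m)$. An \defbold{integrable cocycle} is a measurable map $\alpha:\Omega\rightarrow G$ such that $\ell\circ\alpha$ is integrable. We set $\alpha_0:=1$ and
\[
\alpha_n(\omega):=\alpha(\omega)\alpha(T\omega)\cdots\alpha(T^{n-1}\omega).
\]
The \defbold{growth rate} of $\alpha$ is
\[
\lambda(\alpha):=\lim_{n\rightarrow\infty}\frac1n\int\ell(\alpha_n(\omega))\,dm(\omega).
\]
It does not depend on $U$. By Kingman's theorem, it is also the almost sure limit of $\ell(\alpha_n)/n$. For $V\in\mc{U}$ and an interval $I$ of non-negative integers, we write
\[
V_n(\omega):=\cj{\alpha_n(\omega)}{V}\quad\text{and}\quad V_I(\omega):=\bigcap_{n\in I}V_n(\omega).
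\]
We often suppress $\omega$ from the notation.

\begin{defn}
A \defbold{field} is a map $C$ from $\Omega$ to the closed subgroups of $G$ such that $\{\omega\mid C(\omega)\cap X\neq\emptyset\}$ is measurable for every compact open $X\subseteq G$. It is \defbold{invariant} if $C(\omega)=\cj{\alpha(\omega)}{C(T\omega)}$ for all $\omega$. The \defbold{drift} of an invariant field is
\[
\delta(C):=\int\log[C\cap U_1:C\cap U_0]\,dm.
\]
\end{defn}

By \eqref{eq:ratio} and Lemma~\ref{lem:degree}(1), the integrand is measurable and bounded in absolute value by $\ell\circ\alpha$. The intersection of a decreasing sequence of fields is a field, since the test sets $X$ are compact. The closure of the union of an increasing sequence of fields is a field, since they are open.

\begin{lem}\label{lem:drift}
Let $C$ be an invariant field.
\begin{enumerate}[(1)]
\item For all $V\in\mc{U}$ and $n\geq 1$, we have $n\delta(C)=\int\log[C\cap V_n:C\cap V_0]\,dm$. In particular, $\delta(C)\leq\lambda(\alpha)$.
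\item If $C$ is the intersection of a decreasing sequence of invariant fields $C_j$, then $\delta(C_j)\rightarrow\delta(C)$.
\end{enumerate}
\end{lem}
\begin{proof}
$(1)$ The function $u:=\log[C\cap V:C\cap U]$ is bounded, and replacing $U$ by $V$ adds $u\circ T-u$ to the integrand defining $\delta(C)$. This gives the case $n=1$. By invariance, $\log[C\cap V_n:C\cap V_0]$ is the $n$-th Birkhoff sum of $\log[C\cap V_1:C\cap V_0]$, which gives the general case. The integrand is at most $\ell_V(\alpha_n)$, so $\delta(C)\leq\lambda(\alpha)$.

$(2)$ For each $\omega$, Lemma~\ref{lem:degree} and \eqref{eq:ratio} show that the integrands for $C_j$ and $C$ agree for all large $j$. The claim follows by dominated convergence.
\end{proof}

\subsection{Stable fields}
\begin{defn}
Let $V\in\mc{U}$ and let $E\subseteq\Omega$ have positive measure. The \defbold{stable field} $C^{V,E}$ assigns to $\omega$ the closure of the subgroup
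\[
\{g\in G\mid g\in V_n(\omega)\text{ for all sufficiently large }n\text{ such that }T^n\omega\in E\}.
\]
\end{defn}
\noindent This is an invariant field. It shrinks when $V$ shrinks or $E$ grows. The sets $E\neq\Omega$ are only needed for non-uniform lattices.

\begin{thm}\label{thm:stable}
Let $\alpha$ be an integrable cocycle. For every $V\in\mc{U}$ and every $E\subseteq\Omega$ of positive measure, $\delta(C^{V,E})=\lambda(\alpha)$.
\end{thm}

We first treat $E=\Omega$. Fix $V\in\mc{U}$ and put
\[
C:=C^{V,\Omega}=\ol{\bigcup_{n\geq0}V_{[n,\infty)}}\quad\text{and}\quad K_n:=C\cap V_n.
\]
The next two lemmas estimate the denominator and the numerator of $[K_n:K_0]$, respectively.

\begin{lem}\label{lem:denominator}
We have $\int\log|K_0:K_0\cap K_n|\,dm=o(n)$.
\end{lem}
\begin{proof}
Let $f(n)$ be the integral in question, and for $n\geq 1$ set
\[
e_n:=\log|K_0:K_0\cap K_n|-\log|K_1:K_1\cap K_n|.
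\]
The invariance of $C$ and of $m$ gives $\int e_n\,dm=f(n)-f(n-1)$. Submultiplicativity of indices gives $e_n\leq\log|K_0:K_0\cap K_1|\leq\ell_V\circ\alpha$.

Fix $\omega$. The finitely many cosets of $K_0\cap K_1$ in $K_0$ are open in $C$, so each contains an element of the dense subgroup $\bigcup_{j}V_{[j,\infty)}$. These elements lie in $K_n$ for all large $n$. For such $n$, we have $K_0=(K_0\cap K_n)(K_0\cap K_1)$, and therefore
\[
|K_0:K_0\cap K_n|=|K_0\cap K_1:K_0\cap K_1\cap K_n|\leq|K_1:K_1\cap K_n|.
\]
The positive part of $e_n$ thus tends to zero pointwise. By dominated convergence, $\limsup(f(n)-f(n-1))\leq0$. Since $f\geq0$, the lemma follows.
\end{proof}

\begin{lem}\label{lem:numerator}
We have $\int\log|K_n:K_n\cap K_0|\,dm\geq n\lambda(\alpha)-o(n)$.
\end{lem}
\begin{proof}
Consider the degrees
\[
D_j:=\deg(V_{[1,j]};V_1,V_0)=|V_{[1,j]}:V_{[0,j]}|\quad\text{and}\quad D_\infty:=|V_{[1,\infty)}:V_{[0,\infty)}|.
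\]
By Lemma~\ref{lem:degree}, the sequence $(D_j(\omega))_{j\geq1}$ is non-increasing and eventually equal to $D_\infty(\omega)$. As $\log D_1=\ell_V\circ\alpha$ is integrable, the numbers $\epsilon_j:=\int\log(D_j/D_\infty)\,dm$ tend to zero. Adding one term to the intersection at a time, we see that
\[
|V_n:V_{[0,n]}|=\prod_{i=0}^{n-1}D_{n-i}\circ T^i\quad\text{and}\quad|V_{[n,\infty)}:V_{[0,\infty)}|=\prod_{i=0}^{n-1}D_\infty\circ T^i.
\]
It follows that
\begin{equation}\label{eq:defect}
\int\log\frac{|V_n:V_{[0,n]}|}{|V_{[n,\infty)}:V_{[0,\infty)}|}\,dm=\sum_{j=1}^n\epsilon_j=o(n).
\end{equation}

Put $P:=V_{[n,\infty)}$. This is a subgroup of $K_n$, and $P\cap V_{[0,n]}=V_{[0,\infty)}$. Counting cosets by their volume, we obtain
\begin{align*}
|K_n:K_n\cap K_0|&\geq|P:P\cap V_0|=\frac{\vol(P(V_0\cap V_n))}{\vol(V_0\cap V_n)}\\
&\geq\frac{\vol(PV_{[0,n]})}{\vol(V_0\cap V_n)}=|P:V_{[0,\infty)}|\,\frac{\vol(V_{[0,n]})}{\vol(V_0\cap V_n)}\\
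&=\frac{|V_{[n,\infty)}:V_{[0,\infty)}|}{|V_n:V_{[0,n]}|}\;|V_n:V_0\cap V_n|.
\end{align*}
The logarithm of the last factor is $\ell_V(\alpha_n)$, whose integral is $n\lambda(\alpha)+o(n)$. The lemma now follows from \eqref{eq:defect}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Suppose first that $E=\Omega$. By Lemma~\ref{lem:drift}(1),
\[
n\delta(C)=\int\log|K_n:K_n\cap K_0|\,dm-\int\log|K_0:K_0\cap K_n|\,dm.
\]
Lemmas~\ref{lem:denominator} and \ref{lem:numerator} give $\delta(C)\geq\lambda(\alpha)$, and Lemma~\ref{lem:drift}(1) gives the reverse inequality.

For general $E$, let $r$ be the first return time to $E$. The first return map is ergodic for the normalized measure on $E$, and $\alpha'(\omega):=\alpha_{r(\omega)}(\omega)$ is a cocycle over it. Kac's formula states that
\[
\int_E\sum_{i=0}^{r(\omega)-1}u(T^i\omega)\,dm(\omega)=\int_\Omega u\,dm
\]
for integrable $u$. Taking $u=\ell\circ\alpha$ shows that $\alpha'$ is integrable. Taking for $u$ the integrand defining $\delta(C^{V,E})$ shows that the restriction of $C^{V,E}$ to $E$ has drift $\delta(C^{V,E})/m(E)$ with respect to $\alpha'$. The $n$-th return time is almost surely asymptotic to $n/m(E)$, so $\lambda(\alpha')=\lambda(\alpha)/m(E)$. Finally, the restriction of $C^{V,E}$ to $E$ is the stable field of $\alpha'$ defined by $V$ and the whole space $E$. The first case applied to $\alpha'$ completes the proof.
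\end{proof}

\section{Commensurated subgroups of lattices}

Let $\Gamma\leq H$ be a higher rank lattice, keep the notation of Subsection~\ref{sec:lattices}, and let $\varphi:\Gamma\rightarrow G$ be a homomorphism to a \tdlc group with a compact open subgroup $U$.

We begin with a reduction. Replace $G$ by its open subgroup $\langle\varphi(\Gamma),U\rangle$, in which $U$ has countable index, and then by the quotient of this subgroup by the normal core of $U$. The indices $|U:U\cap\cj{\varphi(\gamma)}{U}|$ are unchanged, and a compact open subgroup normalized by $\Gamma$ in the new group pulls back to one in the old group. The new group is second countable. Its modular function is trivial on $U$, and on $\varphi(\Gamma)$ by Theorem~\ref{thm:NST}, so it is unimodular. We may thus assume that $G$ and $U$ are as in Subsection~\ref{sec:degree}. Put
\[
\alpha(\omega,h):=\varphi(\sigma(\omega,h))\quad\text{and}\quad M(h):=\int_\Omega\ell(\alpha(\omega,h))\,dm(\omega).
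\]
The function $\ell\circ\varphi$ is bounded by a multiple of word length. By Theorem~\ref{thm:integrable}, the $L^2$ norm of $\ell(\alpha(\,\cdot\,,h))$ is therefore bounded for $h$ in a compact set. In particular, $M$ is bounded on compact sets. The cocycle identity gives $M(hh')\leq M(h)+M(h')$ and $M(h\inv)=M(h)$.

\subsection{Vanishing of the growth rate}
The next lemma is where the connectedness of $\Rb$ meets the total disconnectedness of $G$.

\begin{lem}\label{lem:integer}
Let $(a_t)_{t\in\Rb}$ be an unbounded one-parameter subgroup of $H$ whose centralizer $L$ is not amenable. Suppose that $\beta:\Omega\times L\rightarrow\Zb$ satisfies
\[
\beta(\omega,ll')=\beta(\omega,l)+\beta(\omega l,l'),
\]
and that the functions $\beta(\,\cdot\,,l)$ lie in $L^2(\Omega)$, with norms bounded for $l$ in a compact set. Then $\int\beta(\omega,a_1)\,dm(\omega)=0$.
\end{lem}
\begin{proof}
The function $t\mapsto\int\beta(\omega,a_t)\,dm(\omega)$ is additive and locally bounded, so it equals $\theta t$ for some $\theta\in\Rb$. Set $u_t:=\beta(\,\cdot\,,a_t)-\theta t\in L^2_0(\Omega)$. For $l\in L$, expanding $\beta(\omega,la_t)=\beta(\omega,a_tl)$ gives
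\[
u_t(\omega l)-u_t(\omega)=\beta(\omega a_t,l)-\beta(\omega,l).
\]
Taking $Q$ and $\kappa$ from Theorem~\ref{thm:gap}, we deduce that
\[
\|u_t\|_2\leq2\kappa\sup_{l\in Q}\|\beta(\,\cdot\,,l)\|_2\quad\text{for all }t\in\Rb.
\]

The maps $w\mapsto w(\,\cdot\,a_t)+u_t$ define an action of $\Rb$ by affine isometries on the real Hilbert space $L^2(\Omega;\Rb)$, and we have just shown that the orbit of $0$ is bounded. The circumcenter $w$ of this orbit is a fixed point, so $u_t=w-w(\,\cdot\,a_t)$ for every $t$. Since $\beta$ takes integer values, the function $f:=e^{2\pi iw}$ satisfies
\[
f(\,\cdot\,a_t)=e^{2\pi i\theta t}f.
\]
By Theorem~\ref{thm:mixing}, $e^{2\pi i\theta t}=\langle f(\,\cdot\,a_t),f\rangle$ converges as $t\rightarrow\infty$. Hence $\theta=0$.
\end{proof}

\begin{prop}\label{prop:singular}
If $(a_t)_{t\in\Rb}$ is an unbounded one-parameter subgroup of $H$ whose centralizer $L$ is not amenable, then $M(a_t)=o(|t|)$.
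\end{prop}
\begin{proof}
The transformation $T\omega:=\omega a_1$ is ergodic by Theorem~\ref{thm:mixing}, and $\alpha(\,\cdot\,,a_1)$ is an integrable cocycle over $T$ with $\alpha_n(\omega)=\alpha(\omega,a_n)$. Let $\lambda=\lim M(a_n)/n$ be its growth rate. It suffices to show that $\lambda=0$.

Take a decreasing sequence $(V^{(j)})$ in $\mc{U}$ which is a base of identity neighborhoods. Take an increasing sequence $(E_j)$ of compact subsets of $\Omega$ of positive measure whose interiors cover $\Omega$. Define
\[
C(\omega):=\bigcap_jC^{V^{(j)},E_j}(\omega).
\]
Theorem~\ref{thm:stable} and Lemma~\ref{lem:drift}(2) ensure that $\delta(C)=\lambda$.

We claim that $C$ is invariant under the whole centralizer:
\begin{equation}\label{eq:centralizer}
C(\omega)=\cj{\alpha(\omega,l)}{C(\omega l)}\quad\text{for all }\omega\in\Omega\text{ and }l\in L.
\end{equation}
Fix $l$ and $j$, and write $V:=V^{(j)}$. The map $\alpha(\,\cdot\,,l)$ takes finitely many values on the compact set $E_jl\inv$. There is thus $j'$ such that $E_jl\inv\subseteq E_{j'}$ and such that $W:=V^{(j')}$ lies in $\cj{\alpha(\omega',l)}{V}$ for all $\omega'\in E_jl\inv$. Since $l$ commutes with $a_n$,
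\[
\alpha(\omega,l)\,\alpha(\omega l,a_n)=\alpha(\omega,a_n)\,\alpha(\omega a_n,l).
\]
Whenever $T^n(\omega l)\in E_j$, we therefore have $T^n\omega\in E_{j'}$ and $W_n(\omega)\leq\cj{\alpha(\omega,l)}{V_n(\omega l)}$. It follows that
\[
C(\omega)\leq C^{W,E_{j'}}(\omega)\leq\cj{\alpha(\omega,l)}{C^{V,E_j}(\omega l)}.
\]
Intersecting over $j$ gives one inclusion in \eqref{eq:centralizer}. The other is the same inclusion for $\omega l$ and $l\inv$.

For $l\in L$, now define
\[
c(\omega,l):=[C(\omega)\cap\cj{\alpha(\omega,l)}{U}:C(\omega)\cap U]\in\Qb_{>0}.
\]
By \eqref{eq:centralizer}, we have $c(\omega,ll')=c(\omega,l)c(\omega l,l')$. For each prime $p$, let $\beta_p(\omega,l)\in\Zb$ be the exponent of $p$ in $c(\omega,l)$. In view of \eqref{eq:ratio} and Lemma~\ref{lem:degree}(1), $c(\omega,l)$ is a ratio of two positive integers, each at most $e^{\ell(\alpha(\omega,l))}$. Hence
\[
\sum_p|\beta_p(\omega,l)|\log p\leq2\ell(\alpha(\omega,l)).
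\]
Lemma~\ref{lem:integer} thus applies to every $\beta_p$. The same bound allows us to integrate term by term, and we conclude that
\[
\lambda=\delta(C)=\int\log c(\omega,a_1)\,dm=\sum_p\log p\int\beta_p(\omega,a_1)\,dm=0.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:sublinear}
For every higher rank lattice $\Gamma\leq H$ and every homomorphism from $\Gamma$ to a \tdlc group, $M(h)=o(|h|)$ as $h\rightarrow\infty$ in $H$.
\end{thm}
\begin{proof}
Let $K$ be the stabilizer of $o$, which is compact, and let $H=K\exp(\mf{a})K$ be a Cartan decomposition. The restricted roots span the dual of $\mf{a}$, and $\dim\mf{a}\geq2$. There are thus two roots with distinct kernels, and these kernels span $\mf{a}$. Choose a basis $X_1,\dots,X_r$ of $\mf{a}$ such that each $X_i$ is annihilated by some root $\chi_i$.

The element $X_i$ commutes with the root spaces of $\pm\chi_i$, and the subalgebra these generate contains a copy of $\mf{sl}_2(\Rb)$. The centralizer of $(\exp tX_i)_{t\in\Rb}$ is therefore not amenable, so $M(\exp tX_i)=o(|t|)$ by Proposition~\ref{prop:singular}. Any $h\in H$ has the form $k\exp(\sum_it_iX_i)k'$ with $k,k'\in K$ and $t_i=O(|h|)$. Hence
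\[
M(h)\leq2\sup_KM+\sum_{i=1}^rM(\exp t_iX_i)=o(|h|).\qedhere
\]
\end{proof}

\subsection{Existence of an invariant compact open subgroup}
We now bring in property (T).

\begin{thm}\label{thm:fixed}
Let $\Gamma$ be a higher rank lattice with a Kazhdan factor and let $\varphi:\Gamma\rightarrow G$ be a homomorphism to a \tdlc group. Then $\varphi(\Gamma)$ normalizes a compact open subgroup of $G$.
\end{thm}
\begin{proof}
We keep the reduction made at the start of the section. Let $H_1$ be a simple factor of $H$ with property (T), and let $H_2$ be the product of the other simple factors, which may be trivial.

Since $G$ is unimodular, conjugation defines a unitary representation $\pi$ of $G$ on $L^2(G)$, and
\[
\langle\pi(g)1_U,1_U\rangle=\vol(U\cap\cj{g}{U})=e^{-\ell(g)}.
\]
Let $\rho$ be the representation of $H$ induced from $\pi\circ\varphi$. It acts by right translation on the measurable maps $\Phi:H\rightarrow L^2(G)$ such that $\Phi(\gamma x)=\pi(\varphi(\gamma))\Phi(x)$ for $\gamma\in\Gamma$ and $\|\Phi\|\in L^2(\Omega)$. Let $\xi$ be the unit vector in this space that equals $1_U$ on $s(\Omega)$. By Jensen's inequality,
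\[
\langle\rho(h)\xi,\xi\rangle=\int_\Omega e^{-\ell(\alpha(\omega,h))}\,dm(\omega)\geq e^{-M(h)}.
\]

Suppose for contradiction that $\rho$ has no non-zero $H_1$-invariant vector. By property (T), there is then a compactly supported probability measure $\mu$ on $H_1$ with $\|\rho(\mu)\|<1$; see \cite[Chapter 6]{BHV08}. On the support of $\mu^{*n}$, we have $|h|=O(n)$. Theorem~\ref{thm:sublinear} therefore gives
\[
\|\rho(\mu)\|^n\geq\int\langle\rho(h)\xi,\xi\rangle\,d\mu^{*n}(h)\geq e^{-o(n)},
\]
which is impossible. We may thus fix a non-zero $H_1$-invariant vector $\Phi$.

We next pass from vectors to subgroups. For non-zero $f\in L^2(G)$, set
\[
W(f):=\{g\in G\mid|\langle f(g\inv\,\cdot\,),f\rangle|\geq\tfrac12\|f\|^2\}.
\]
Matrix coefficients of the regular representation are continuous and vanish at infinity, so $W(f)$ is a compact identity neighborhood. Moreover, $W(\pi(g)f)=\cj{g}{W(f)}$. For $\epsilon>0$, put
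\[
\mc{V}_\epsilon(f):=\{V\in\mc{U}\mid V\subseteq W(f)\text{ and }\vol(V)\geq\epsilon\},
\]
and put $\mc{V}_\epsilon(0):=\emptyset$. The map $\mc{V}_\epsilon$ is Borel and $G$-equivariant. For $V,V'\in\mc{V}_\epsilon(f)$, we have
\[
|V:V\cap V'|=\frac{\vol(VV')}{\vol(V')}\leq\frac{\vol(W(f)^2)}{\epsilon},
\]
so $\mc{V}_\epsilon(f)$ is bounded whenever it is non-empty.

The set of $\Gamma x\in\Omega$ for which $\mc{V}_\epsilon(\Phi(x))\neq\emptyset$ is $H_1$-invariant, and it has positive measure for small $\epsilon$. Fix such an $\epsilon$. By ergodicity of $H_1$, this set is conull. Lemma~\ref{lem:center} now supplies a measurable map
\[
\Psi:H\rightarrow\mc{U},\qquad\Psi(x):=N(\mc{V}_\epsilon(\Phi(x))),
\]
defined almost everywhere, which is invariant under right translation by $H_1$ and satisfies $\Psi(\gamma x)=\cj{\varphi(\gamma)}{\Psi(x)}$ for $\gamma\in\Gamma$.

It remains to show that $\Psi$ is essentially constant. For $l\in H_2$, the set
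\[
Y_l:=\{\Gamma x\in\Omega\mid\Psi(xl)=\Psi(x)\}
\]
is well-defined and $H_1$-invariant, so it is null or conull. Since $\mc{U}$ is countable, $\Psi$ is constant on a set $B\subseteq H$ of positive measure. For $l$ close to the identity, $B\cap Bl\inv$ has positive measure, so $Y_l$ is conull. As $H_2$ is connected, $\Psi$ is invariant under right translation by $H_2$, and hence by $H=H_1H_2$. The map $\Psi$ is thus essentially constant, and its value is normalized by $\varphi(\Gamma)$.
\end{proof}

\begin{rmk}
Theorem~\ref{thm:fixed} has no analogue over $\Qb_p$. A lattice in $\SL_3(\Qb_p)$ has property (T), yet it normalizes no compact open subgroup of $\SL_3(\Qb_p)$. The step that fails is the last one in Lemma~\ref{lem:integer}: if $t$ only ranges over $\Zb$, one concludes merely that $\theta$ is an integer.
\end{rmk}

\subsection{The Margulis--Zimmer conjecture}
We finally translate Theorem~\ref{thm:fixed} back to discrete groups, along the lines of \cite{SW13}.

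\begin{cor}\label{cor:outer}
Let $\Gamma$ be a higher rank lattice with a Kazhdan factor and let $\psi:\Gamma\rightarrow\Delta$ be a homomorphism to any group. If $\psi(\Gamma)$ commensurates $\Lambda\leq\Delta$, then $\psi(\Gamma)$ normalizes a subgroup of $\Delta$ commensurate with $\Lambda$.
\end{cor}
\begin{proof}
We may assume that $\Delta=\langle\psi(\Gamma),\Lambda\rangle$, so that $\Delta$ commensurates $\Lambda$. By Theorem~\ref{thm:fixed}, the image of $\Gamma$ in the Schlichting completion normalizes a compact open subgroup. The preimage of this subgroup in $\Delta$ is as required.
\end{proof}

\begin{cor}\label{cor:inner}
Let $\Gamma$ be a higher rank lattice with a Kazhdan factor.
\begin{enumerate}[(1)]
\item Every commensurated subgroup of $\Gamma$ is finite or has finite index.
\item Every homomorphism from $\Gamma$ to a \tdlc group either has finite kernel and discrete image, or has relatively compact image.
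\end{enumerate}
\end{cor}
\begin{proof}
By Corollary~\ref{cor:outer}, a commensurated subgroup of $\Gamma$ is commensurate with a normal subgroup, so $(1)$ follows from Theorem~\ref{thm:NST}. For $(2)$, apply $(1)$ to the preimage of a compact open subgroup.
\end{proof}

Let $k$ be a number field, with set of archimedean places $S_\infty$, and let $\Gb$ be a connected, simply connected, absolutely almost simple $k$-group. For a finite set of places $S\supseteq S_\infty$, a subgroup of $\Gb(k)$ is \defbold{$S$-arithmetic} if it is commensurate with $\Gb(\mc{O}_S)$, where $\mc{O}_S$ is the ring of $S$-integers.

\begin{thm}\label{thm:S-arithmetic}
Suppose that $\sum_{v\in S_\infty}\rk_{k_v}\Gb\geq2$ and that $\Gb(k_v)$ is non-compact with property (T) for some $v\in S_\infty$. If $\Gamma\leq\Gb(k)$ is $S$-arithmetic and $\Lambda$ is a commensurated subgroup of $\Gamma$, then $\Lambda$ is finite or $S'$-arithmetic for some $S_\infty\subseteq S'\subseteq S$.
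\end{thm}
\begin{proof}
The group $\Gamma_0:=\Gamma\cap\Gb(\mc{O}_{S_\infty})$ embeds as an irreducible lattice in the product of the non-compact groups $\Gb(k_v)$ with $v\in S_\infty$. It is thus a higher rank lattice with a Kazhdan factor. By Corollary~\ref{cor:outer}, $\Gamma_0$ normalizes some $\Lambda'\leq\Gamma$ commensurate with $\Lambda$. Set $\Delta:=\Lambda'\Gamma_0$.

Every group $\Delta$ between $\Gamma_0$ and $\Gamma$ is $S'$-arithmetic for some $S_\infty\subseteq S'\subseteq S$; see \cite{V87,LZ89}. We recall the argument. Take closures in $\prod_{v\in S\setminus S_\infty}\Gb(k_v)$. By strong approximation, $\ol{\Gamma_0}$ is compact and open, so $\ol{\Delta}$ is open. Let $S'$ consist of $S_\infty$ and the places $v$ at which $\ol{\Delta}$ has unbounded projection. For such a place, every proper open subgroup of $\Gb(k_v)$ is compact \cite{Pr82}, and $\Gb(k_v)$ is simple modulo its finite center. Hence $\ol{\Delta}$ projects onto $\Gb(k_v)$, and the open normal subgroup $\ol{\Delta}\cap\Gb(k_v)$ is all of $\Gb(k_v)$. The group $\ol{\Delta}$ is thus the product of these factors with a compact open subgroup of the remaining ones, so $\Gamma\cap\ol{\Delta}$ is $S'$-arithmetic. Finally, $\Gamma\cap\ol{\Delta}=\Delta(\Gamma\cap\ol{\Gamma_0})$, and $\Gamma_0$ has finite index in $\Gamma\cap\ol{\Gamma_0}$. Therefore $\Delta$ has finite index in $\Gamma\cap\ol{\Delta}$.

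The subgroup $\Lambda'$ is normal in the $S'$-arithmetic group $\Delta$, and $\sum_{v\in S'}\rk_{k_v}\Gb\geq2$. By the normal subgroup theorem for such groups \cite[Chapter VIII]{M91}, $\Lambda'$ is finite or has finite index in $\Delta$. We conclude that $\Lambda$ is finite or $S'$-arithmetic.
\end{proof}

\end{document}
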